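# $G_2$-instantons with prescribed holonomy on a whole component of the $G_2$ moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence theorems for $G_2$-instantons that need neither a degenerating metric nor a transversality assumption. Every compact manifold with holonomy $G_2$, with $b_2>0$ and with an orientation-reversing isometric involution carries one-parameter families of irreducible $\mathrm{SU}(2)$-instantons on infinitely many bundles. Under one further cohomological condition, a compact connected Lie group is the holonomy group of an instanton if and only if its centre has dimension at most $b_2$. We then exhibit a 23-dimensional connected component of a moduli space of holonomy $G_2$ metrics on which these hypotheses hold everywhere. For every metric in this component, all compact connected semisimple groups occur, in families of arbitrarily large dimension, and infinitely many $\mathrm{SU}(2)$-bundles have non-compact instanton moduli spaces.

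## 1 Introduction

Compact manifolds with holonomy $G_2$ were first obtained in [Joy96], and further constructions followed in [Kov03, KL11, JK21]. Each construction produces metrics close to a degenerate limit. These metrics belong to a smooth moduli space of dimension $b_3$, but little is known about that space away from the limit.

The programme of [DT98, DS11] proposes to study it with $G_2$-instantons. Their moduli spaces have expected dimension zero, so one would like to count them and to follow the count as the metric varies. In dimension four, the corresponding theory has an existence theorem valid for all metrics [Tau84] and a transversality theorem valid for generic metrics [FU84]. It is a basic question whether either has an analogue for holonomy $G_2$.

Every holonomy $G_2$ metric comes with some instantons: its Levi-Civita connection, line bundles with harmonic curvature, flat connections, and the connections associated with these. The other published examples on compact manifolds come from gluing, on resolutions of orbifolds in [Wal13, Pla22, Gut25] and on twisted connected sums in [SW15, Wal16, MNS21]. For instance, [Pla22] finds at least 246 distinct $\mathrm{SO}(3)$-instantons on the simplest resolution of $T^7/\Gamma$, and one on a resolution of $(T^3\times \mathrm{K3})/\mathbb Z_2^2$. Gluing gives no information once the metric has left a neighbourhood of the limit.

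Our main result holds on an entire connected component of the moduli space (cf. Theorem 5.6):

**Theorem.** *There is a closed simply connected 7-manifold $M$ with $b_2=8$ and $b_3=23$, and a connected component $\mathcal C$ of its moduli space of torsion-free $G_2$-structures, such that the following holds for every $[\varphi]\in\mathcal C$.*

1. *A compact connected Lie group $G$ is the holonomy group of a $G_2$-instanton over $(M,\varphi)$ if and only if the centre of $G$ has dimension at most 8.*
2. *If such a group $G$ is non-abelian, then instantons with holonomy $G$ exist on infinitely many bundles, and in families of arbitrarily large dimension.*
3. *There are infinitely many $\mathrm{SU}(2)$-bundles, each of which carries a sequence of irreducible $G_2$-instantons $A_n$ with $\sup|F_{A_n}|\to\infty$.*

As far as we know, this is the first existence theorem for instantons beyond the obvious ones that survives all deformations of the metric. It also appears to give the first instantons with holonomy $E_8$ on a compact manifold with holonomy $G_2$. Parts 2 and 3 show that neither transversality nor compactness can be achieved by choosing the torsion-free $G_2$-structure generically. In particular, the loss of compactness is not confined to walls in the $G_2$ moduli space.

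The existence statements come from a general result (cf. Theorem 4.4 and Corollary 4.8):

**Theorem.** *Let $M$ be a closed manifold with holonomy $G_2$, and let $\sigma$ be an orientation-reversing isometric involution. Let $N$ be the coassociative part of its fixed set.*

1. *If $b_2(M)>0$, then infinitely many $\mathrm{SU}(2)$-bundles over $M$ carry one-parameter families of $G_2$-instantons with holonomy $\mathrm{SU}(2)$.*
2. *Suppose that some $c\in H^2(M;\mathbb Z)$ satisfies $\sigma^*c=c$ and $\int_Nc^2<0$. Then the compact connected groups that occur as holonomy groups of $G_2$-instantons over $M$ are exactly those whose centre has dimension at most $b_2(M)$.*

Part 2 applies to suitable metrics on both manifolds studied in [Pla22] (cf. Corollaries 5.1 and 5.3). We obtain no result for metrics without such an involution, and we do not define an enumerative invariant.

The method is as follows. For $\sigma$-invariant connections, the infinitesimal deformations are invariant and the obstructions are anti-invariant, so the expected dimension need not vanish. We compute it at abelian instantons. A Borsuk–Ulam argument then produces nearby solutions, however large the obstruction space is. To obtain a prescribed holonomy group, we carry out this argument along a chain of subalgebras. Finally, if $\sigma$ acts by $-1$ on $H^3(M;\mathbb R)$, then no deformation of the metric can destroy it.

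The closest earlier work is [Gut25]. There, obstructions that are anti-invariant under a $\mathbb Z_2$-action are used to glue a one-parameter family of instantons near an orbifold limit. That parity can protect moduli is also known in three-dimensional supersymmetric field theory [GKW18]. Our index computation uses the device of [Fre98], and the proof of non-compactness follows the cobordism arguments of [Don83, FS85].

Section 2 collects background, and Section 3 contains the index computations. Section 4 constructs the instantons, and Section 5 gives the examples. Two auxiliary results, one topological and one Lie-theoretic, are proved in the appendix.

## 2 Background

### 2.1 $G_2$-structures and Involutions

Throughout, $M$ is a closed connected 7-manifold with a torsion-free $G_2$-structure $\varphi$, and $\psi=*\varphi$. Except in one computation on a torus, the holonomy is $G_2$. This is equivalent to $\pi_1(M)$ being finite [Joy00, Proposition 10.2.2]. On the product of $\mathbb R^3$ with a hyperkähler 4-manifold $X$, our convention is

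$$\varphi=dx_{123}-\sum_i dx_i\wedge\omega_i,\qquad \psi=\mathrm{vol}_X-\sum_{\text{cyclic}}dx_{jk}\wedge\omega_i. \tag{1}$$

**Definition 2.1.** An *anti-$G_2$ involution* is a diffeomorphism $\sigma$ of $M$ with $\sigma^2=\mathrm{id}$ and $\sigma^*\varphi=-\varphi$.

Such a map is an orientation-reversing isometry, and $\sigma^*\psi=\psi$. Conversely, every orientation-reversing isometric involution is anti-$G_2$, because $\varphi$ spans the parallel 3-forms and determines the orientation.

At a fixed point, $-d\sigma$ is an element of $G_2$ of order at most two. The fixed set therefore consists of finitely many points and a closed coassociative submanifold $N$, possibly empty or disconnected [Joy00, Section 10.8]. We orient $N$ by $\psi$.

Let $\mathcal T$ be the moduli space of torsion-free $G_2$-structures on $M$, modulo diffeomorphisms isotopic to the identity.

**Theorem 2.2** (Theorem 10.4.4 in [Joy00] and its proof). *The space $\mathcal T$ is a manifold of dimension $b_3(M)$. Given $\varphi$, consider the torsion-free structures $\varphi'$ sufficiently close to $\varphi$ with $\pi_7(d^*\varphi')=0$, where $\pi_7$ and $d^*$ are defined by $\varphi$. These structures are determined by their classes in $H^3(M;\mathbb R)$, and they represent all points of $\mathcal T$ near $[\varphi]$.*

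**Theorem 2.3** (Theorem 11.6.1 in [Joy00]). *Given $\lambda,\mu,\nu>0$, the following holds for all sufficiently small $t>0$. Let $\varphi'$ be a closed $G_2$-structure on a closed manifold, with injectivity radius at least $\mu t$ and curvature bounded by $\nu t^{-2}$. Suppose that a 3-form $\chi$ satisfies $d^*\chi=d^*\varphi'$ and*

$$\|\chi\|_{L^2}\le\lambda t^4,\qquad \|\chi\|_{C^0}\le\lambda t^{1/2},\qquad \|d^*\chi\|_{L^{14}}\le\lambda.$$

*Then there is a torsion-free $G_2$-structure $\varphi=\varphi'+d\eta$ close to $\varphi'$.*

**Remark 2.4.** The form $d\eta$ is the limit of an iteration which involves no choices and which changes sign with $(\varphi',\chi)$. So if an involution sends $\varphi'$ and $\chi$ to their negatives, then it is an anti-$G_2$ involution of $\varphi$.

### 2.2 Gauge Theory on $G_2$-manifolds

A connection $A$ is a *$G_2$-instanton* if $\mathsf e(A):=*(\psi\wedge F_A)$ vanishes. For every connection, the Bianchi identity gives

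$$d_A^*\,\mathsf e(A)=0. \tag{2}$$

Let $E$ be a vector bundle with a metric connection $A$. For $f\in\Omega^0(E)$ and $a\in\Omega^1(E)$, put

$$D_Aa=*(\psi\wedge d_Aa),\qquad L_A(f,a)=(d_A^*a,\ d_Af+D_Aa).$$

Then $L_A$ is a self-adjoint elliptic operator of Dirac type [Wal13]. If $A$ is an instanton, then $D_Ad_A=0$ and $d_A^*D_A=0$. In this case $\ker L_A$ is the direct sum of the parallel sections and

$$\mathcal H(E):=\ker d_A^*\cap\ker D_A\subset\Omega^1(E).$$

A real 2-form with $\omega\wedge\psi=0$ satisfies $*\omega=-\omega\wedge\varphi$. Since $b_1(M)=0$, every harmonic 2-form is of this type [Joy00, Section 10.2]. We will use three consequences.

- The instantons on a Hermitian line bundle are the connections with harmonic curvature. There is exactly one up to gauge.
- If $0\ne c\in H^2(M;\mathbb R)$, then $\int_Mc^2\wedge\varphi<0$, so $c^2\neq0$.
- The trivial connection has $\mathcal H=0$. Indeed, $a\in\mathcal H$ satisfies $\|da\|^2=-\int da\wedge da\wedge\varphi=0$, so it is harmonic.

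## 3 The Index of Invariant Abelian Instantons

From now on $\sigma$ is an anti-$G_2$ involution. Suppose that $\hat\sigma$ is an involutive lift of $\sigma$ to $E$ preserving the metric and the connection $A$. Then $\hat\sigma^*$ commutes with $d_A$ and $d_A^*$, and anticommutes with $D_A$. Hence

$$S(f,a):=(-\hat\sigma^*f,\ \hat\sigma^*a)\qquad\text{satisfies}\qquad SL_A=-L_AS.$$

We write $\mathcal H^\pm(E)$ for the $\pm1$-eigenspaces of $\hat\sigma^*$ on $\mathcal H(E)$.

Let $c\in H^2(M;\mathbb Z)$ be a non-torsion class with $\sigma^*c=\pm c$. Let $\mathcal L_0$ be the corresponding line bundle with its instanton, and put

$$\mathcal L=\mathcal L_0\otimes\sigma^*\mathcal L_0\quad\text{if }\sigma^*c=c,\qquad\qquad \mathcal L=\mathcal L_0\otimes\sigma^*\overline{\mathcal L_0}\quad\text{if }\sigma^*c=-c. \tag{3}$$

In both cases $c_1(\mathcal L)=2c$, and exchanging the factors defines an involutive lift $\hat\sigma$ preserving the instanton. In the first case $\hat\sigma$ is complex linear and is the identity over the fixed set. In the second case it is antilinear.

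### 3.1 Invariant Classes

**Proposition 3.1.** *If $\sigma^*c=c$, then for all $k\ne0$*

$$\dim_{\mathbb C}\mathcal H^+(\mathcal L^k)-\dim_{\mathbb C}\mathcal H^-(\mathcal L^k)=p(k):=-1-\frac{k^2}{2}\int_Nc^2 .$$

*Proof.* Put $\operatorname{ind}(E)=\operatorname{tr}(S|_{\ker L_A})$. This is the index of $L_A$ as a map from the $+1$-eigenspace of $S$ to the $-1$-eigenspace. For $k\neq0$ the bundle $\mathcal L^k$ has no parallel sections, so the left-hand side is $\operatorname{ind}(\mathcal L^k)$.

As in [Fre98], let $\mathbb Z_2$ act by $S$ on the domain of $L_A$ and by $-S$ on its target. Then $L_A$ is equivariant, with Lefschetz number $2\operatorname{ind}(E)$. If $\hat\sigma$ is the identity over the fixed set, the Lefschetz formula [AS68, Section 3] gives

$$\operatorname{ind}(E)=\sum_F\int_F\operatorname{ch}(E)\,\tau_F .$$

Here $F$ runs over the fixed components, and $\tau_F\in H^*(F;\mathbb Q)$ is independent of $E$. The degree zero part of $\tau_F$ depends only on the symbol and the action at one point of $F$. Since $G_2$ acts transitively on coassociative planes, it is a universal constant for coassociative $F$. So there is a universal constant $\tau$ such that, for any line bundle $\Lambda$ with such a lift,

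$$\operatorname{ind}(\Lambda^k)=q_0+q_1k+\tau k^2\int_Nc_1(\Lambda)^2$$

for some numbers $q_0,q_1$. Complex conjugation shows that this is even in $k$, so $q_1=0$. For $k=0$ and $b_1(M)=0$, the kernel consists of the constant functions, on which $S=-1$. Hence $q_0=-1$ on $M$.

To find $\tau$, take $T^3\times T^4$ with the structure (1) and $\sigma=(-\mathrm{id},\mathrm{id})$. Let $\Lambda$ be pulled back from a line bundle on $T^4$ with non-zero anti-self-dual curvature. Then $L_A^2$ is the sum of the Laplacian of $T^3$ and a non-negative operator on $T^4$, so $\ker L_A$ is pulled back from $T^4$.

On such sections, the eigenspaces of $S$ for $+1$ and $-1$ are $\Omega^1(T^4,\Lambda)$ and $\Omega^0(T^4,\Lambda)^{4}\cong(\Omega^0\oplus\Omega^+)(T^4,\Lambda)$. Under this identification $L_A$ becomes $d_A^*\oplus d_A^+$, cf. [Pla22, Section 4.3.3]. Its index is $-\int_{T^4}c_1(\Lambda)^2$. As $N$ consists of eight copies of $T^4$, we get $\tau=-\frac18$. Substituting $c_1(\mathcal L)=2c$ finishes the proof. ∎

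### 3.2 Anti-invariant Classes

**Proposition 3.2.** *If $\sigma^*c=-c$, there is an integer $m>0$ such that $\dim_{\mathbb C}\mathcal H(\mathcal L^k)$ is odd for all non-zero $k\in m\mathbb Z$.*

*Proof.* Let $E$ be a Real bundle in the sense of [Ati66], that is, a complex vector bundle with an antilinear involutive lift of $\sigma$. Choose an invariant metric and connection. The map $S$ exchanges the eigenspaces of $L_A$ for $\lambda$ and $-\lambda$. So the parity of $\dim_{\mathbb C}\ker L_A$ is constant under deformation of these choices, and it defines a homomorphism $KR(M)\to\mathbb Z_2$. Its value on the trivial line bundle is 1.

The element $x=[\mathcal L]-1$ is nilpotent. Indeed, $M$ has a finite cover by closed invariant sets $U_1,\dots,U_n$ over which $\mathcal L$ has a nowhere vanishing invariant section. So $x$ lifts to each $KR(M,U_j)$, and $x^n$ lifts to $KR(M,M)=0$.

If $m\ge n$ is a power of two, then $[\mathcal L^m]=(1+x)^m\equiv1$ modulo $2KR(M)$. The same holds for $\mathcal L^k$ with $k\in m\mathbb Z$. For $k\neq0$ we have $\ker L_A=\mathcal H(\mathcal L^k)$, and the claim follows. ∎

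## 4 The Construction of Instantons

We first reduce the instanton equation near an abelian solution to finitely many equations. We solve these for $\mathrm{SU}(2)$ in Section 4.2 and for general groups in Sections 4.3 and 4.4. Section 4.5 treats non-compactness.

### 4.1 The Finite-dimensional Reduction

Let $G$ be compact, simple and simply connected. Let $0\ne\xi\in\mathfrak g$ satisfy $\exp(2\pi\xi)=1$. For $k>0$, the resulting homomorphism $\mathrm U(1)\to G$ turns $\mathcal L^k$ into a $G$-bundle $P_k$ with an instanton $A$, whose holonomy algebra is $\mathbb R\xi$. All holonomy algebras below are taken at a fixed base point coming from the circle bundle of $\mathcal L^k$.

Each $\operatorname{ad}\xi$-invariant subspace $\mathfrak m\subset\mathfrak g$ defines a parallel subbundle $\mathfrak m_P$ of the adjoint bundle. We write $\mathcal H(\mathfrak m)=\mathcal H(\mathfrak m_P)$ and $\mathcal H=\mathcal H(\mathfrak g)$, and give these spaces the $L^2$ norm. By Section 2.2,

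$$\mathcal H(\mathfrak m)=0\qquad\text{if }[\xi,\mathfrak m]=0. \tag{4}$$

The $A$-parallel automorphisms of the Lie algebra bundle $\mathfrak g_P$ form the compact group $Z=\{z\in\operatorname{Aut}(\mathfrak g):z\xi=\xi\}$. The same is true over the universal cover $\tilde M$, which is compact.

**Lemma 4.1.** *Let $a,b\in\Omega^1(\mathfrak g_P)$ be sufficiently small in $C^0$, with $d_A^*a=d_A^*b=0$. Suppose that a section $u$ of $\operatorname{End}(\mathfrak g_P)$, over $M$ or $\tilde M$, intertwines $A+a$ and $A+b$. Then $d_Au=0$ and $u\operatorname{ad}(a)=\operatorname{ad}(b)u$.*

*Proof.* The hypothesis is $d_Au=u\operatorname{ad}(a)-\operatorname{ad}(b)u$. Write $u=u_0+u_1$, with $u_0$ parallel and $u_1$ orthogonal to the parallel sections. The form $u_0\operatorname{ad}(a)-\operatorname{ad}(b)u_0$ is coclosed. Pairing with $d_Au_1$ and using the Poincaré inequality gives

$$\|d_Au_1\|^2\le C(\|a\|_{C^0}+\|b\|_{C^0})\|d_Au_1\|^2 .$$

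Hence $u_1=0$. ∎

**Proposition 4.2.** *On a small ball about $0\in\mathcal H$ there are real analytic $Z$-equivariant maps $v\mapsto a(v)\in\Omega^1(\mathfrak g_P)$ and $v\mapsto\kappa(v)\in\mathcal H$, with $a(0)=0$, such that:*

1. *$d_A^*a(v)=0$, and the orthogonal projection of $a(v)$ to $\mathcal H$ is $v$.*
2. *$A_v:=A+a(v)$ is an instanton if and only if $\kappa(v)=0$.*
3. *$\langle\kappa(v),[\xi,v]\rangle=0$.*
4. *If $\mathfrak s$ is a subalgebra containing $\xi$ and $v\in\mathcal H(\mathfrak s)$, then $a(v)$ takes values in $\mathfrak s_P$.*
5. *If a lift $\hat\sigma$ of $\sigma$ to $\mathfrak g_P$ preserves $A$ and the bracket, then $\kappa(\hat\sigma^*v)=-\hat\sigma^*\kappa(v)$.*
6. *If $A_v$ and $A_{v'}$ are related by an automorphism of $\mathfrak g_P$, then $v'\in Zv$.*

*Proof.* Fix $s\geq6$. Let $\mathcal X$ and $\mathcal Y$ be the spaces of $d_A^*$-closed 1-forms of Sobolev class $L^2_s$ and $L^2_{s-1}$. Let $\Pi$ be the $L^2$-orthogonal projection onto $\ker d_A^*$, and define $\Phi:\mathcal X\to\mathcal Y$ by

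$$\Phi(a)=\Pi\,\mathsf e(A+a)=D_Aa+\tfrac12\Pi*(\psi\wedge[a\wedge a]).$$

The operator $D_A$ is an isomorphism between the orthogonal complements of $\mathcal H$. By the analytic implicit function theorem, for small $v$ there is a unique small $h(v)\perp\mathcal H$ with $\kappa(v):=\Phi(v+h(v))\in\mathcal H$. Put $a(v)=v+h(v)$, which is smooth by elliptic regularity. This gives item 1. Uniqueness gives equivariance and items 4 and 5, and Lemma 4.1 gives item 6.

For item 2, suppose that $\kappa(v)=0$. Then $\mathsf e(A_v)=d_Af$ with $f\perp\ker d_A$. By (2),

$$0=\langle d_Af,\ d_Af+[a(v),f]\rangle\geq(1-C\|a(v)\|_{C^0})\|d_Af\|^2,$$

so $\mathsf e(A_v)=0$. The converse is clear.

For item 3, pair (2) with the $A$-parallel section $\xi$. This gives $\langle\mathsf e(A_v),[\xi,a(v)]\rangle=0$. As $[\xi,a(v)]$ is coclosed, we may replace $\mathsf e(A_v)$ by $\kappa(v)$, and then $a(v)$ by $v$. ∎

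### 4.2 Structure Group $\mathrm{SU}(2)$

**Lemma 4.3.** *Let $\mathfrak s\cong\mathfrak{su}(2)$ be a subalgebra containing $\xi$. If $v\in\mathcal H(\mathfrak s)$ is small and non-zero, then $A_v$ has holonomy algebra $\mathfrak s$.*

*Proof.* The holonomy algebra lies in $\mathfrak s$ by Proposition 4.2(4). If it is smaller, it is abelian. Then $\mathfrak s_P$ has a non-zero $A_v$-parallel section $f$ over $\tilde M$. Lemma 4.1, applied to $\operatorname{ad}f$, shows that $f$ is $A$-parallel and commutes with $a(v)$. So $f$ is a multiple of $\xi$, and $[\xi,v]=0$. By (4), $v=0$. ∎

**Theorem 4.4.** *Let $M$ be a closed manifold with holonomy $G_2$ that has an anti-$G_2$ involution and $b_2(M)>0$. Then infinitely many $\mathrm{SU}(2)$-bundles over $M$ carry a one-parameter family of pairwise gauge inequivalent $G_2$-instantons with holonomy $\mathrm{SU}(2)$.*

*Proof.* There is a non-torsion integral class with $\sigma^*c=\pm c$. Take $\mathcal L$ as in (3) and $\xi=\operatorname{diag}(i,-i)$. The bundles $E_k=\mathcal L^k\oplus\mathcal L^{-k}$ are pairwise non-isomorphic for $k>0$, because $c_2(E_k)=-4k^2c^2$. We have $\mathfrak g_P=\mathbb R\xi\oplus\mathcal L^{2k}$ and $\mathcal H=\mathcal H(\mathcal L^{2k})$. The lift of $\sigma$ to $\mathcal L$ induces a lift to $\mathfrak g_P$. We claim that, for infinitely many $k$, the map $\kappa$ has a zero on every small sphere about the origin.

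*Case 1: $\sigma^*c=c$.* Choose $k$ with $p(2k)\neq0$, which excludes at most one value. The group $Z$ contains an element acting as $-1$ on $\mathcal L^{2k}$, so $\kappa$ is odd. If $p(2k)<0$, we compose the lift with this element, which exchanges $\mathcal H^+$ and $\mathcal H^-$. By Proposition 3.1 we then have $\dim\mathcal H^+>\dim\mathcal H^-$. By Proposition 4.2(5), $\kappa$ maps $\mathcal H^+$ to $\mathcal H^-$. The Borsuk–Ulam theorem gives the claim.

*Case 2: $\sigma^*c=-c$.* Choose $k\in m\mathbb Z$, with $m$ as in Proposition 3.2. The lift is antilinear, so $\mathcal H^-=i\mathcal H^+$, and $\mathcal H^+$ has odd real dimension. By Proposition 4.2(5), $v\mapsto i\kappa(v)$ is a vector field on a ball in $\mathcal H^+$. Since $[\xi,v]=2iv$, Proposition 4.2(3) says that it is tangent to the spheres about the origin. These have even dimension, so the vector field has a zero on each of them.

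The curve selection lemma now gives a non-constant analytic arc $v(t)$ in $\kappa^{-1}(0)$ with $v(0)=0$. The norm $|v(t)|$ is strictly increasing for small $t>0$. So the instantons $A_{v(t)}$ are pairwise inequivalent by Proposition 4.2(6). They have holonomy $\mathrm{SU}(2)$ by Lemma 4.3. ∎

### 4.3 Controlling the Holonomy

For larger groups, a non-zero solution of $\kappa(v)=0$ may have small holonomy. We exclude this by enlarging the holonomy algebra one step at a time.

**Definition 4.5.** A *ladder* for $\mathfrak g$ consists of an element $\xi$ as above, a chain of subalgebras

$$\mathbb R\xi=\mathfrak s_0\subset\mathfrak s_1\subset\dots\subset\mathfrak s_r=\mathfrak g,$$

and commuting involutions $z_1,\dots,z_r\in\operatorname{Aut}(\mathfrak g)$ which preserve every $\mathfrak s_j$. We require that $\mathfrak s_1\cong\mathfrak{su}(2)$. For each $i\geq1$ we also require that $\mathfrak s_i$ is semisimple and has an orthogonal decomposition $\mathfrak s_i=\mathfrak s_{i-1}\oplus\mathfrak c_i\oplus\mathfrak p_i$ such that:

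- (a) $z_i=+1$ on $\mathfrak s_{i-1}\oplus\mathfrak c_i$ and $z_i=-1$ on $\mathfrak p_i$;
- (b) $[\mathfrak s_{i-1},\mathfrak c_i]=0$;
- (c) $\mathfrak p_i$ is an irreducible real $\mathfrak s_{i-1}$-module, $[\xi,\mathfrak p_i]\ne0$, and $\mathfrak p_i$ generates $\mathfrak s_i$.

Every compact simple Lie algebra has a ladder, by Proposition A.2. Fix one. Its key property is:

$$\text{every proper subalgebra of }\mathfrak s_i\text{ containing }\mathfrak s_{i-1}\text{ is fixed pointwise by }z_i. \tag{5}$$

Indeed, such a subalgebra meets $\mathfrak c_i\oplus\mathfrak p_i$ in an $\mathfrak s_{i-1}$-submodule. By (b) and (c), this submodule either lies in $\mathfrak c_i$ or contains $\mathfrak p_i$. The latter is impossible, since $\mathfrak p_i$ generates $\mathfrak s_i$.

The $z_j$ lie in $Z$ and preserve each $\mathfrak p_i$. For $j>i$, the involution $z_j$ is the identity on $\mathfrak p_i$. By (4) we have $\mathcal H(\mathfrak s_i)=\bigoplus_{j\le i}\mathcal H(\mathfrak p_j)$, and we write $v=v_1+\dots+v_r$ accordingly.

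A non-zero component $v_i$ could arise merely from rotating the earlier components by an element of $Z$. To rule this out, let $\mathfrak p_i^0=\{\eta\in\mathfrak p_i:[\xi,\eta]=0\}$, and define $\mu_i:\mathcal H\to\mathfrak p_i^0$ by

$$\langle\mu_i(v),\eta\rangle=\langle v_i,\ [\eta,v_1+\dots+v_{i-1}]\rangle\qquad\text{for all }\eta\in\mathfrak p_i^0.$$

These maps commute with all the $z_j$.

**Proposition 4.6.** *There are arbitrarily small $\epsilon_1,\dots,\epsilon_r>0$ with the following property. If $|v_i|=\epsilon_i$ and $\mu_i(v)=0$ for all $i$, then $A_v$ has holonomy $G$.*

*Proof.* We choose the $\epsilon_i$ inductively, so that $A_v$ has holonomy algebra $\mathfrak s_i$ for all $v$ in the compact set

$$\Sigma_i=\{v\in\mathcal H(\mathfrak s_i):\ |v_j|=\epsilon_j\text{ and }\mu_j(v)=0\text{ for all }j\le i\}.$$

For $i=1$ this is Lemma 4.3. Let $i\geq2$. We show that every sufficiently small $\epsilon_i$ works. If not, there is a sequence $v^n=u^n+w^n$ with

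$$u^n\to u\text{ in }\Sigma_{i-1},\qquad 0\neq w^n\to0\text{ in }\mathcal H(\mathfrak p_i),\qquad\mu_i(v^n)=0,$$

such that the holonomy algebra $\mathfrak k_n$ of $A_{v^n}$ is a proper subalgebra of $\mathfrak s_i$.

*Step 1: a conjugate of $z_i$ fixes $\mathfrak k_n$.* Write $\mathfrak k_n=\mathfrak k_n'\oplus\mathfrak z_n$, with $\mathfrak k_n'$ semisimple and $\mathfrak z_n$ the centre. A compact Lie algebra has only finitely many conjugacy classes of semisimple subalgebras. So, after passing to a subsequence, $\mathfrak k_n'=\operatorname{Ad}(g_n)\mathfrak k'$ for a fixed $\mathfrak k'$ and elements $g_n\to1$ of $\exp\mathfrak s_i$. We may also assume that $\mathfrak z_n$ converges to some $\mathfrak z$, which is abelian and commutes with $\mathfrak k'$.

The connection $A_u$ has holonomy algebra $\mathfrak s_{i-1}$. By the Ambrose–Singer theorem, this algebra is spanned by finitely many parallel translates of values of the curvature. These depend continuously on the connection in the $C^1$ topology, so $\mathfrak s_{i-1}\subset\mathfrak k'\oplus\mathfrak z$. Since $\mathfrak s_{i-1}$ is semisimple, it lies in $\mathfrak k'$. Applying (5) to $\operatorname{Ad}(g_n)^{-1}\mathfrak k_n$, we see that

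$$\zeta_n:=\operatorname{Ad}(g_n)\,z_i\operatorname{Ad}(g_n)^{-1}$$

fixes $\mathfrak k_n$ pointwise.

*Step 2: this conjugate fixes $v^n$.* Over $\tilde M$, the automorphism $\zeta_n$ commutes with the holonomy of $A_{v^n}$, so it extends to a parallel section of $\operatorname{End}(\mathfrak g_P)$. Lemma 4.1 shows that $\zeta_n\in Z$ and $\zeta_nv^n=v^n$.

Write $g_n=\exp(\eta_n)h_n$, with $\eta_n\to0$ in $\mathfrak p_i$ and $h_n\in\exp(\mathfrak s_{i-1}\oplus\mathfrak c_i)$. With $R=\operatorname{ad}\eta_n$, we get $\zeta_n=e^{2R}z_i$. As $R$ is small, $\zeta_n\xi=\xi$ implies $R\xi=0$. So $\eta_n\in\mathfrak p_i^0$, and $R$ acts on $\mathcal H$.

*Step 3: the contradiction.* The equation $\zeta_nv^n=v^n$ reads $e^{2R}(u^n-w^n)=u^n+w^n$. Equivalently, $w^n=\tanh(R)u^n$. Therefore $Ru^n=(R\coth R)w^n$, where $R\coth R=1+O(R^2)$ is defined by its power series. For large $n$,

$$0=\langle\mu_i(v^n),\eta_n\rangle=\langle w^n,Ru^n\rangle\geq\tfrac12|w^n|^2>0 .$$

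This contradiction completes the induction. ∎

### 4.4 Arbitrary Structure Groups

We now assume:

$$\text{there is }c\in H^2(M;\mathbb Z)\text{ with }\sigma^*c=c\text{ and }\int_Nc^2<0. \tag{$\star$}$$

We use this class in (3). Then $p(k)$ is increasing for $k>0$ and tends to infinity.

**Theorem 4.7.** *Assume $(\star)$. Let $G$ be compact, simple and simply connected, and define $P_k$ using a ladder. If $2p(k)>\dim G$, then $P_k$ carries a $G_2$-instanton with holonomy $G$. Moreover, it carries a smooth family of pairwise inequivalent such instantons of dimension at least $2p(k)-2\dim G-1$.*

*Proof.* The lift of $\sigma$ to $\mathcal L$ induces a lift to $\mathfrak g_P$ which commutes with $Z$. Put

$$V_i=\mathcal H^+(\mathfrak p_i),\qquad W_i=\mathcal H^-(\mathfrak p_i)\oplus\mathfrak p_i^0 .$$

The bundle $(\mathfrak p_i)_P$ is the sum of a trivial bundle with fibre $\mathfrak p_i^0$ and line bundles $\mathcal L^{kw}$ with $w\geq1$. By Definition 4.5(c), at least one line bundle occurs. Proposition 3.1 gives

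$$d_i:=\dim_{\mathbb R}V_i-\dim_{\mathbb R}W_i=2\sum_wp(kw)-\dim\mathfrak p_i^0\ \geq\ 2p(k)-\dim G>0 .$$

Let $S(V_i)$ be the sphere of radius $\epsilon_i$, with $\epsilon_i$ from Proposition 4.6. By Proposition 4.2(5) we have a real analytic map

$$(\kappa,\mu_1,\dots,\mu_r):\ S(V_1)\times\dots\times S(V_r)\longrightarrow W_1\oplus\dots\oplus W_r ,$$

and it commutes with $z_1,\dots,z_r$. By Proposition A.1, its zero set $Y$ is non-empty and contains a submanifold of dimension $\sum(d_i-1)$. For $v\in Y$, the connection $A_v$ is an instanton with holonomy $G$.

An element of $Z$ fixing $v\in Y$ commutes with $\operatorname{Ad}G$, so it is trivial. Thus $Z$ acts freely on an invariant open set $U\supset Y$. On our submanifold, the projection $U\to U/Z$ has rank at least

$$\sum(d_i-1)-\dim Z\ \geq\ 2p(k)-2\dim G-1 .$$

It is therefore injective on a ball of this dimension. The corresponding instantons are pairwise inequivalent by Proposition 4.2(6). ∎

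**Corollary 4.8.** *Assume $(\star)$. A compact connected Lie group $G$ is the holonomy group of a $G_2$-instanton over $M$ if and only if its centre has dimension at most $b_2(M)$. If such a group is non-abelian, then instantons with holonomy $G$ exist on infinitely many bundles, and in families of arbitrarily large dimension.*

*Proof.* Let $b$ be the dimension of the centre. An instanton with holonomy $G$ induces one with holonomy $G/[G,G]\cong\mathrm U(1)^b$. Its $b$ curvature forms are harmonic and linearly independent, so $b\le b_2(M)$.

Conversely, let $b\le b_2(M)$. Write $G$ as a finite central quotient of $G_1\times\dots\times G_l\times\mathrm U(1)^b$, with each $G_j$ simple and simply connected. Take $b$ line bundles with linearly independent real Chern classes. For each $j$, take an instanton from Theorem 4.7 with parameter $k_j$. The class $p_1$ of its adjoint bundle is a fixed non-zero multiple of $k_j^2c^2$, so we can choose the $k_j$ to make these real classes distinct.

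The holonomy algebra $\mathfrak k$ of the product connection surjects onto $\mathbb R^b$ and onto every $\mathfrak g_j$. So each $\mathfrak g_j$ is the isomorphic image of a simple ideal of $\mathfrak k$. If two indices had the same ideal, their adjoint bundles would be isomorphic over $\tilde M$, contrary to the choice of the $k_j$. Hence $\mathfrak k$ is the whole Lie algebra, and the induced $G$-connection has holonomy $G$.

For the last statement, let $k_1\to\infty$. The adjoint bundles then have unbounded $p_1$. The members of each family stay inequivalent after passing to the quotient group, since Proposition 4.2(6) distinguishes their adjoint connections. ∎

### 4.5 Non-compactness

**Theorem 4.9.** *Let $M$ be simply connected, and let $c$ satisfy $(\star)$. Suppose that $\pm c$ are the only classes in $H^2(M;\mathbb R)$ with square $c^2$. If $d:=p(2k)>0$, then $E_k=\mathcal L^k\oplus\mathcal L^{-k}$ carries irreducible $\mathrm{SU}(2)$-instantons $A_n$ with $\sup|F_{A_n}|\to\infty$.*

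*Proof.* A reducible instanton on $E_k$ splits as $\Lambda\oplus\Lambda^{-1}$ with $c_1(\Lambda)^2=4k^2c^2$. Since $H^2(M;\mathbb Z)$ has no torsion, it is gauge equivalent to $A$. So it suffices to show that the curvatures of the instantons on $E_k$ are not uniformly bounded. Suppose that they are. By [Uhl82] and elliptic regularity, their moduli space is then compact in the smooth topology.

Let $\mathcal B$ be the space of $\hat\sigma$-invariant $L^2_s$ connections on $E_k$, modulo invariant gauge transformations. Let $\mathcal B^*$ be its irreducible part, and let $\mathcal M\subset\mathcal B$ consist of the instantons. Fix $x_0\in N$, and recall that $\hat\sigma$ is the identity over $x_0$.

*Step 1: $\mathcal M$ is compact and has exactly one reducible point.* Suppose that $B$ and a gauge transform $u(B)$ are both invariant. Then $u^{-1}\hat\sigma^*u$ is $B$-parallel and equals the identity at $x_0$, so $u$ is invariant. In particular, $[A]$ is the only reducible point of $\mathcal M$.

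Given $[B_n]\in\mathcal M$, pass to a subsequence and choose gauge transformations with $u_n(B_n)$ convergent. The lifts $\hat\sigma_n=u_n\hat\sigma u_n^{-1}$ preserve $u_n(B_n)$ and are the identity over $x_0$. By parallel transport, they converge smoothly to a lift $\hat\sigma_\infty$.

For large $n$, the endomorphism $1+\hat\sigma_\infty\hat\sigma_n$ is a positive function times an $\mathrm{SU}(2)$ gauge transformation $w_n$. We have $w_n\to1$ and $w_n\hat\sigma_n=\hat\sigma_\infty w_n$. After replacing $u_n$ by $w_nu_n$, all the $\hat\sigma_n$ with $n\ge n_0$ agree. Then $u_{n_0}^{-1}u_n$ is invariant, so $[B_n]$ converges in $\mathcal B$.

*Step 2: the local structure.* By (2), $\mathsf e$ is a section of the Hilbert bundle over $\mathcal B^*$ whose fibre at $B$ consists of the anti-invariant 1-forms in $\ker d_B^*$. At a zero, its linearisation is Fredholm, with kernel $\mathcal H^+$ and cokernel $\mathcal H^-$ of the adjoint connection of $B$. Its index is that of $L_B$ between the eigenspaces of $S$. This does not depend on the invariant connection. Computing it at $A$, where the adjoint bundle is $\mathbb R\oplus\mathcal L^{2k}$, gives $2d-1$.

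A neighbourhood of $[A]$ in $\mathcal B$ is the quotient of a ball in the invariant part of $\mathcal X$ by the circle $Z$. Since $d_A$ is injective on anti-invariant sections, $\Pi$ identifies the fibres over this ball with the anti-invariant part of $\mathcal Y$. It identifies $\mathsf e$ with $\Phi$.

Choose a complex linear surjection $\ell:\mathcal H^+(\mathcal L^{2k})\to\mathcal H^-(\mathcal L^{2k})$. Replace $\Phi(a)$ by

$$\Phi(a)+\rho(\|a\|)\,\ell(\operatorname{pr}_{\mathcal H}a),$$

where $\rho$ is a cut-off function with small support, equal to 1 near zero. The new map is $Z$-equivariant. Its derivative at 0 is surjective with kernel $\mathbb C^d$, on which $Z$ acts by scalars. So near $[A]$ the new zero set is a cone over $\mathbb{CP}^{d-1}$, cut out transversally.

There are no new reducible zeros, since a reducible connection in the ball has $[\xi,a]=0$ by Lemma 4.1, and there the added term vanishes. The added term is also bounded in $L^2_s$. So the new zeros in the ball are bounded in $L^2_{s+1}$, and the zero set is still compact.

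*Step 3: the cobordism.* Outside a small neighbourhood of $[A]$, the zero set is a compact subset of $\mathcal B^*$. As in [Don83], choose finitely many sections that span the cokernels along this subset, are supported in small slice balls in $\mathcal B^*$, and are bounded in $L^2_s$. Add a small generic linear combination of them. The zero set stays compact by the same estimate, and it becomes transverse by Sard's theorem. Removing a small cone leaves a compact manifold in $\mathcal B^*$ with boundary $\mathbb{CP}^{d-1}$.

The fibre of the adjoint bundle at $x_0$ defines a rank three real vector bundle over $\mathcal B^*$. On this boundary it restricts to $\mathbb R\oplus\mathcal O(\pm1)$. So its class $w_2^{d-1}$ evaluates to 1 on $\mathbb{CP}^{d-1}$, which is impossible for a boundary. ∎

## 5 Examples

### 5.1 Examples on the Resolution of $T^7/\Gamma$

Let $\Gamma$ be the group from [Joy96] used in [Pla22, Section 5.1]. It acts on $\mathbb R^7/\mathbb Z^7$ with generators

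$$\begin{aligned}\alpha(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\ \beta(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\ \gamma(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).\end{aligned}$$

The singular set consists of twelve 3-tori. Resolve each by $T^3\times X_{\mathrm{EH}}$, where $X_{\mathrm{EH}}$ is the Eguchi–Hanson space. Use for this one of the three complex structures on the normal space determined by the coordinate directions of $T^3$.

**Corollary 5.1.** *This resolution has holonomy $G_2$ metrics for which the conclusions of Corollary 4.8 hold.*

*Proof.* The map $\sigma(x)=-x$ commutes with $\Gamma$ and reverses the flat 3-form. Near a torus fixed by $\alpha$, it lifts to $(-\mathrm{id},\mathrm{id})$ on $T^3\times X_{\mathrm{EH}}$.

Each torus fixed by $\beta$ or $\gamma$ is preserved by $\sigma\alpha$, which acts on the normal coordinates by $\operatorname{diag}(-1,-1,1,1)$. This map is holomorphic or antiholomorphic for the chosen complex structure. It therefore lifts to $X_{\mathrm{EH}}$, and acts on the hyperkähler triple with the same signs as on the flat triple.

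The forms glued with radial cut-off functions are thus anti-invariant, and Remark 2.4 applies. Let $c$ be Poincaré dual to $T^3\times S^2$ over a torus fixed by $\alpha$. It is invariant. Near its support, $N$ consists of eight copies of $X_{\mathrm{EH}}$, so $\int_Nc^2=-16$. ∎

### 5.2 Examples on Resolutions of $(T^3\times\mathrm{K3})/\mathbb Z_2^2$

Let $X$ be a hyperkähler K3 surface with commuting involutions $\alpha$ and $\beta$, both having fixed points, such that

$$\alpha^*(\omega_1,\omega_2,\omega_3)=(\omega_1,-\omega_2,-\omega_3),\qquad\beta^*(\omega_1,\omega_2,\omega_3)=(-\omega_1,\omega_2,-\omega_3). \tag{6}$$

Let them act on $T^3=\mathbb R^3/(\mathbb Z^2\times4T\mathbb Z)$, where $T>0$, by

$$\alpha(x)=(x_1,-x_2,-x_3),\qquad\beta(x)=(-x_1,x_2,2T-x_3).$$

The structure (1) descends to $Y=(T^3\times X)/\langle\alpha,\beta\rangle$, on which $x_3$ ranges over $[0,T]$. The singular set consists of two copies of $S^1\times\operatorname{fix}(\alpha)$ at $x_3=0$ and two copies of $S^1\times\operatorname{fix}(\beta)$ at $x_3=T$. Let $M$ be the resolution of $Y$ as in [JK21, Section 7.3]. We use its description as a twisted connected sum of the type in [KL11], which is recalled in the next proof.

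**Proposition 5.2.** *The manifold $M$ is simply connected. For large $T$, it has a torsion-free $G_2$-structure with an anti-$G_2$ involution $\sigma$ covering $(-\mathrm{id}_{T^3},\mathrm{id}_X)$. Suppose that $\operatorname{fix}(\alpha)$ contains a sphere $C$, and let $c$ be Poincaré dual to the exceptional locus over one copy of $S^1\times C$. Then $\sigma^*c=c$ and $\int_Nc^2=-8$.*

*Proof.* The part $x_3<T$ of $Y$ is an open subset of $S^1\times(\mathbb C^*\times X)/\langle\alpha\rangle$. Here $S^1$ has coordinate $x_1$, and $\mathbb C^*$ has coordinate $w=e^{2\pi i(x_2+ix_3)}$. In these terms $\varphi=dx_1\wedge\omega+\operatorname{Re}\Omega$, for a product Calabi–Yau structure with $\omega=dx_{23}-\omega_1$. Let $V_\alpha$ be the blow-up of $(\mathbb C^*\times X)/\langle\alpha\rangle$ along its singular curves. Define $V_\beta$ in the same way at $x_3=T$, with $x_2$ as the circle coordinate. Then $M$ is the union of truncations of $S^1\times V_\alpha$ and $S^1\times V_\beta$. Both threefolds are simply connected, and hence so is $M$ [KL11, Sections 2 and 4].

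Each threefold is the complement of an anticanonical K3 surface with trivial normal bundle in a projective threefold. The class of $\omega$, minus a small multiple of the sum of the exceptional divisors, is the restriction of a Kähler class [KL11, Section 4]. By [HHN15, Theorems D and E], it contains a Calabi–Yau metric compatible with $\Omega$ that is exponentially asymptotic to the product metric, and this metric is unique.

On $Y$, the map $\sigma$ is also represented by $(-x_1,x_2,x_3;\alpha)$. On $S^1\times V_\alpha$ it lifts to the reflection of the circle times a holomorphic involution $\tau$. On $S^1\times V_\beta$ it lifts to the identity times an antiholomorphic involution. These involutions preserve, respectively reverse, the Kähler class. By uniqueness they preserve, respectively reverse, the Calabi–Yau Kähler form. So $\sigma$ reverses both asymptotically cylindrical $G_2$-structures.

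On each end, the 3-form and the 4-form differ from (1) by exact forms. Integration along $x_3$ gives exponentially decaying primitives, which we cut off near $x_3=T/2$ by a function of $x_3$. This gives closed forms $\varphi_T$ and $\psi_T$ on $M$, with $\sigma^*\varphi_T=-\varphi_T$ and $\sigma^*\psi_T=\psi_T$. The form $\chi=\varphi_T-*\psi_T$ and its derivatives are exponentially small in $T$, and are supported in a set of bounded volume. The curvature and the injectivity radius are controlled uniformly in $T$. So Theorem 2.3 and Remark 2.4 apply, with $t$ small and fixed and $T$ large.

Finally, let $D\subset V_\alpha$ be the exceptional divisor over $\{w_0\}\times C$, where $w_0=\pm1$. It is preserved by the holomorphic map $\tau$, so $\sigma^*c=c$. Near $D$, the fixed set of $\tau$ consists of two disjoint surfaces: the proper transform $F_1$ of $\{w_0\}\times X/\langle\alpha\rangle$, and the proper transform $F_2$ of $(\mathbb C^*/\mathbb Z_2)\times C$.

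Each $F_j$ meets $D$ transversally in a copy of $C$. In $F_1$ this curve has self-intersection $2\,C\cdot C=-4$, and in $F_2$ it has self-intersection 0. Near $S^1\times D$ we have $N=\{0,\frac12\}\times(F_1\cup F_2)$, and $\psi$ induces the complex orientation. Hence $\int_Nc^2=2(-4+0)=-8$. ∎

The roles of $\alpha$ and $\beta$ can be exchanged by passing to the triple $(\omega_2,\omega_1,-\omega_3)$. In the example of [Pla22, Section 5.2], the fixed set of $\beta$ is a sphere. This gives:

**Corollary 5.3.** *The resolution of $(T^3\times\mathrm{K3})/\mathbb Z_2^2$ considered in [Pla22] has holonomy $G_2$ metrics for which the conclusions of Corollary 4.8 hold.*

### 5.3 An Example on a Whole Component

In general the metrics above lie in a proper submanifold of the moduli space. The next proposition gives a condition under which the symmetry survives every deformation.

**Proposition 5.4.** *Let $\sigma$ be an anti-$G_2$ involution of $(M,\varphi)$ which acts as $-1$ on $H^3(M;\mathbb R)$. Let $\mathcal C$ be the connected component of $[\varphi]$ in $\mathcal T$. Then every $G_2$-structure representing a point of $\mathcal C$ has an anti-$G_2$ involution homotopic to $\sigma$, whose oriented coassociative fixed set is homologous to $N$.*

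*Proof.* Let $\mathcal C'\subset\mathcal C$ be the set of points with this property. We show that it is open and closed.

Let $\varphi_0$ have such an involution $\sigma_0$. Let $\varphi'$ be a nearby torsion-free structure satisfying the slice condition of Theorem 2.2 at $\varphi_0$. Then $-\sigma_0^*\varphi'$ is also nearby, is torsion-free, and satisfies the slice condition. It has the same cohomology class as $\varphi'$, so it equals $\varphi'$. Thus $\sigma_0$ is anti-$G_2$ for $\varphi'$, and by continuity the orientation of its fixed set is unchanged. Hence $\mathcal C'$ is open.

A point in the closure of $\mathcal C'$ is represented by a smooth limit $\varphi_\infty$ of structures $\varphi_n$ which have such involutions $\sigma_n$. These are isometries of smoothly convergent metrics. So a subsequence converges smoothly to an anti-$G_2$ involution $\sigma_\infty$ of $\varphi_\infty$.

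For large $n$, let $f_n(x)$ be the midpoint of $x$ and $\sigma_\infty\sigma_n(x)$ in the limit metric. Then $f_n\to\mathrm{id}$ smoothly, and $f_n\sigma_n=\sigma_\infty f_n$. So $f_n$ is a diffeomorphism isotopic to the identity which identifies the two fixed sets. Since $\psi_n\to\psi_\infty$, it preserves their orientations for large $n$. Hence $\mathcal C'$ is closed. ∎

We now apply Section 5.2 to the quartic surface

$$X=\{z_0^4=z_1^4+z_2^4+z_3^4\}\subset\mathbb{CP}^3,$$

with the commuting involutions

$$\alpha(z)=[\bar z_0:\bar z_1:\bar z_2:\bar z_3],\qquad\beta(z)=[\bar z_0:\bar z_1:\bar z_2:-\bar z_3].$$

Let $\omega_3$ be the Ricci-flat Kähler form in the hyperplane class. By uniqueness, both involutions reverse it. Let $\omega_1+i\omega_2$ be the holomorphic 2-form given in the chart $z_0=1$ by a real multiple of $z_3^{-3}dz_1\wedge dz_2$, scaled so that the triple is hyperkähler. Then (6) holds.

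The fixed set of $\alpha$ is $\{y\in\mathbb R^3:y_1^4+y_2^4+y_3^4=1\}$, a single sphere. The automorphism $z_3\mapsto iz_3$ conjugates $\alpha$ to $\beta$, so $\operatorname{fix}(\beta)$ is also a sphere. The singular set of $Y$ therefore has four components $S^1\times C_j$, where each $C_j$ is a sphere. We number them so that $j=1,2$ come from $\alpha$. Let $S^1\times D_j$ be the exceptional loci, and let $e_j$ be their Poincaré duals.

**Lemma 5.5.** *The resulting manifold $M$ has $b_2=8$ and $b_3=23$. The involution $\sigma$ acts as $-1$ on $H^3(M;\mathbb R)$. The only classes in $H^2(M;\mathbb R)$ with square $e_1^2$ are $\pm e_1$.*

*Proof.* All cohomology has real coefficients. The fibres of $M\to Y$ over $S^1\times C_j$ are spheres on which $e_j$ has degree $-2$. Hence

$$H^q(M)=H^q(Y)\oplus\bigoplus_{j=1}^4H^{q-2}(S^1\times C_j)\wedge e_j .$$

The fixed set of $\alpha\beta$ in $X$ is a plane quartic curve, with Euler characteristic $-4$. By the Lefschetz formula, the traces of $\alpha$, $\beta$ and $\alpha\beta$ on $H^2(X)$ are $0$, $0$ and $-6$. So the invariant subspace $K\subset H^2(X)$ has dimension $(22-6)/4=4$.

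Both $H^1(T^3)$ and $H^2(T^3)$ are the sum of the three non-trivial characters of $\mathbb Z_2^2$. Therefore $H^2(Y)=K$, and

$$H^3(Y)=\mathbb R\,dx_{123}\oplus\big(H^1(T^3)\otimes H^2(X)\big)^{\mathbb Z_2^2}$$

has dimension $1+18$. This gives $b_2=4+4$ and $b_3=19+4$.

The map $(-\mathrm{id},\mathrm{id})$ acts as $-1$ on $H^3(Y)$. The remaining generators of $H^3(M)$ are $\theta_j\wedge e_j$, where $\theta_j$ is the 1-form of the circle. For $j=1,2$, the map $\sigma$ reverses $\theta_j=dx_1$ and fixes $e_j$. For $j=3,4$, it fixes $\theta_j=dx_2$ and maps $D_j$ to itself antiholomorphically, so it reverses $e_j$. Thus $\sigma^*=-1$ on $H^3(M)$.

Every $h\in K$ vanishes on the spheres $C_j$. Indeed, $\operatorname{fix}(\alpha)$ is oriented by $\omega_1$, so $\beta$ maps it to itself reversing its orientation. The same argument applies to $\operatorname{fix}(\beta)$. Hence $h\,e_j=0$, and a class $c'=h+\sum a_je_j$ has square

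$$c'^2=h^2+\sum_ja_j^2e_j^2 .$$

Suppose that $c'^2=e_1^2$. Each $D_j$ is a ruled surface over a sphere, so $D_j^3=K_{D_j}^2=8$. Pairing with $\theta_j\wedge e_j$ gives $a_1^2=1$ and $a_2=a_3=a_4=0$. Then $h^2=0$, and pairing with $dx_{123}$ gives $\int_Xh^2=0$. The space $K$ is orthogonal to $\omega_1,\omega_2,\omega_3$, so it is negative definite. Hence $h=0$. ∎

**Theorem 5.6.** *Let $M$ be this manifold, and let $\mathcal C\subset\mathcal T$ be the connected component containing a structure from Proposition 5.2. For every $[\varphi]\in\mathcal C$:*

1. *A compact connected Lie group is the holonomy group of a $G_2$-instanton over $(M,\varphi)$ if and only if its centre has dimension at most 8.*
2. *Every such non-abelian group occurs on infinitely many bundles, and in families of arbitrarily large dimension.*
3. *For every $k\geq1$, the $\mathrm{SU}(2)$-bundle $\mathcal L^k\oplus\mathcal L^{-k}$ with $c_1(\mathcal L)=2e_1$ carries irreducible $G_2$-instantons with unbounded curvature. In particular, its instanton moduli space is not compact.*

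*Proof.* Since $M$ is simply connected, every structure in $\mathcal C$ has holonomy $G_2$. By Lemma 5.5 and Propositions 5.2 and 5.4, each has an anti-$G_2$ involution which fixes $e_1$ and satisfies $\int_Ne_1^2=-8$. So $(\star)$ holds with $c=e_1$, and $p(k)=4k^2-1$. Parts 1 and 2 follow from Corollary 4.8. Part 3 follows from Theorem 4.9 and Lemma 5.5. ∎

## A Appendix

### A.1 A Borsuk–Ulam Theorem for Products of Spheres

The following result is of a standard type, cf. [FH88]. We include a proof of the version we need.

**Proposition A.1.** *Let $\Delta=\mathbb Z_2^r$ have generators $z_1,\dots,z_r$. For each $i$, let $V_i$ and $W_i$ be orthogonal representations of $\Delta$ on which $z_i=-1$, and $z_j=+1$ for all $j>i$. Suppose that $d_i=\dim V_i-\dim W_i>0$ for all $i$. Then the zero set of every real analytic equivariant map*

$$S(V_1)\times\dots\times S(V_r)\to W_1\oplus\dots\oplus W_r$$

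*is non-empty and contains a submanifold of dimension $\sum(d_i-1)$.*

*Proof.* The action on the product of spheres is free. Indeed, if $z_j$ is the generator of least index occurring in an element, then that element acts as $-1$ on $V_j$. Put

$$B_i=\big(S(V_1)\times\dots\times S(V_i)\big)/\langle z_1,\dots,z_i\rangle .$$

Then $B_i\to B_{i-1}$ is a bundle with fibre $\mathbb P(V_i)$. Let $y_i\in H^1(B_i;\mathbb Z_2)$ be the class of the character dual to $z_i$. It restricts to the standard degree one class on the fibre.

The map defines a section of the bundle over $B_r$ associated with $\bigoplus W_i$. The mod 2 Euler class of this bundle is $e=\prod e(W_i)$. Here $e(W_i)$ is a product of $\dim W_i$ factors, each equal to $y_i$ plus a class from $B_{i-1}$. Put $y=\prod y_i^{d_i-1}$. The class $e(W_i)y_i^{d_i-1}$ restricts to the top class of $\mathbb P(V_i)$, so repeated integration over the fibres gives $\langle e\,y,[B_r]\rangle=1$.

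The class $e$ vanishes on the complement of the zero set of the section. So that set is non-empty, and $y$ is non-zero on each of its neighbourhoods. A compact real analytic set is a neighbourhood retract and has a finite stratification by submanifolds. It therefore has a stratum of dimension at least $\deg y=\sum(d_i-1)$. ∎

### A.2 Existence of Ladders

**Proposition A.2.** *Every compact simple Lie algebra has a ladder.*

*Proof.* For $\mathfrak{so}(n)$, take $\mathfrak s_i=\mathfrak{so}(i+2)$, and let $\xi$ be twice the standard generator of $\mathfrak{so}(2)$. Let $z_i$ be conjugation by the reflection of the coordinate $x_{i+2}$. Then $\mathfrak c_i=0$ and $\mathfrak p_i=\mathbb R^{i+1}$, and all the conditions hold.

For the other types, order the simple roots $\alpha_1,\dots,\alpha_r$ so that the initial segments have the following types:

$$A_1\subset A_2\subset\dots\subset A_n,\qquad C_1\subset C_2\subset\dots\subset C_n,\qquad A_1\subset G_2,$$

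$$C_1\subset C_2\subset C_3\subset F_4,\qquad A_1\subset\dots\subset A_5\subset E_6\subset E_7\subset E_8 .$$

Here $\alpha_1$ is long for $C_n$ and $F_4$, and short for $G_2$. Let $\mathfrak s_i$ be the compact simple subalgebra belonging to $\alpha_1,\dots,\alpha_i$, and let $\xi\in\mathfrak s_1$ be given by the coroot of $\alpha_1$. Let $z_i$ act trivially on the Cartan subalgebra, and by $(-1)^{n_i}$ on the root space of $\sum n_j\alpha_j$. These involutions commute and preserve every $\mathfrak s_j$.

The first step is $\mathfrak{so}(2)\subset\mathfrak{so}(3)$. In each later step, $z_i$ defines a Hermitian or quaternionic symmetric pair [Wol65], with the following decomposition.

| $\mathfrak s_{i-1}$ | $\mathfrak s_i$ | $\mathfrak c_i$ | $\mathfrak p_i$ |
|---|---|---|---|
| $\mathfrak{su}(n)$, $n\ge2$ | $\mathfrak{su}(n+1)$ | $\mathfrak u(1)$ | $\mathbb C^n$ |
| $\mathfrak{sp}(n)$ | $\mathfrak{sp}(n+1)$ | $\mathfrak{sp}(1)$ | $\mathbb H^n$ |
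| $\mathfrak{su}(2)$ | $\mathfrak g_2$ | $\mathfrak{sp}(1)$ | $S^3\mathbb C^2=\mathbb H^2$ |
| $\mathfrak{sp}(3)$ | $\mathfrak f_4$ | $\mathfrak{sp}(1)$ | $\Lambda^3_0\mathbb C^6=\mathbb H^7$ |
| $\mathfrak{su}(6)$ | $\mathfrak e_6$ | $\mathfrak{sp}(1)$ | $\Lambda^3\mathbb C^6=\mathbb H^{10}$ |
| $\mathfrak e_6$ | $\mathfrak e_7$ | $\mathfrak u(1)$ | $\mathbb C^{27}$ |
| $\mathfrak e_7$ | $\mathfrak e_8$ | $\mathfrak{sp}(1)$ | $\mathbb C^{56}=\mathbb H^{28}$ |

In each row, $\mathfrak p_i$ is an irreducible complex representation of $\mathfrak s_{i-1}$ that is not of real type. It is therefore irreducible over $\mathbb R$. It is faithful, so $[\xi,\mathfrak p_i]\neq0$. Finally, $\mathfrak p_i+[\mathfrak p_i,\mathfrak p_i]$ is a non-zero ideal of the simple algebra $\mathfrak s_i$, so $\mathfrak p_i$ generates $\mathfrak s_i$. ∎
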